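\documentclass[11pt,a4paper]{article}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\vr}{vr}
\DeclareMathOperator{\vrad}{vrad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{The exact asymptotic volume of projective tensor products\\ and the entanglement threshold for random states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the unit ball of $\ell_{p_1}^n\otimes_\pi\dots\otimes_\pi\ell_{p_k}^n$ and its polar attain asymptotic equality in Urysohn's inequality as soon as three of the exponents are at least $2$. For three or more Hilbert spaces this gives explicit limiting constants for the volume radius and for the nuclear norm of a Gaussian tensor. The same method yields the exact asymptotic volume radius of the set of separable quantum states and of its dual. As a consequence, we locate the entanglement threshold for random induced states on $\mathbb C^n\otimes\mathbb C^n$, which Aubrun, Szarek and Ye placed between $cn^3$ and $Cn^3\log^2n$. It equals $(1+o(1))n^3/(4E_4^2)\approx0.0777\,n^3$, where $E_4$ is the ground state energy of the spherical $4$-spin model. The proofs rest on the observation that a slightly smoothed Gibbs average of elementary tensors is an almost linear function of the disorder.
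\end{abstract}

\section{Introduction \& Main Results}

The volume radius of a convex body $K\subset\mathbb R^N$ is
\[
\vrad(K):=\bigl(\operatorname{vol}_N(K)/\operatorname{vol}_N(B_2^N)\bigr)^{1/N}.
\]
Dividing the volume radius of the unit ball $B_X$ of a normed space by that of its John ellipsoid gives the volume ratio $\vr(X)$. Projective tensor products were among the first examples for which this invariant was estimated, by Szarek and Tomczak-Jaegermann \cite{ST} and by Sch\"utt \cite{Sch}. For two Hilbert spaces one can go beyond orders of magnitude. The singular value decomposition reduces the volume to an integral from random matrix theory, and the limiting constants are known \cite{SR,KPT}.

With three or more factors there is no such decomposition. The same difficulty arises in quantum information theory, where the separable states form the projective tensor product of the local state spaces. The size of this set and of its polar decides when a random state is entangled; see \cite{AS,ASY} and the monograph \cite{ABMB}.

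\subsection{Main Results \& Previous Work}

Let
\[
X:=\ell_{p_1}^n\otimes_\pi\dots\otimes_\pi\ell_{p_k}^n,\qquad 1\le p_1,\dots,p_k\le\infty,
\]
over the real field. The number of factors and the exponents are fixed, all implicit constants may depend on them, and $a_n\sim b_n$ means that $a_n/b_n\to1$ as $n\to\infty$. Since $X$ has enough symmetries,
\begin{equation}\label{eq:vr}
\vr(X)=\vrad(B_X)\,\bigl\|\id:\ell_2^{n^k}\to X\bigr\|.
\end{equation}
Giladi, Prochno, Sch\"utt, Tomczak-Jaegermann and Werner \cite{GPSTW} determined the order of $\vrad(B_X)$, and that of the embedding norm for many exponents. Prochno \cite{Pro} recently found the embedding norm up to logarithmic factors for $k=3$ and $p_1\le p_2\le2\le p_3$. We are concerned with the exact asymptotics of the first factor in \eqref{eq:vr}.

Write $G$ for a standard Gaussian vector. The inequality $|G|^2\le\|G\|_X\|G\|_{X^*}$ gives a trivial lower bound for the projective norm of $G$. Our first result says that this bound is asymptotically exact.

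\begin{thmalpha}\label{thm:A}
Assume that at least three of the exponents $p_1,\dots,p_k$ lie in $[2,\infty]$. Then
\begin{equation}\label{eq:A}
\E\|G\|_X\;\E\|G\|_{X^*}\sim n^k,
\end{equation}
and
\[
\vrad(B_X)\sim\frac1{\vrad(B_{X^*})}\sim\frac{\E\|G\|_{X^*}}{n^{k/2}}.
\]
\end{thmalpha}

Thus $B_X$ asymptotically attains equality in the inequalities of Urysohn and Santal\'o, at the level of volume radii. Two factors do not suffice: for $\ell_2^n\otimes_\pi\ell_2^n$ the left-hand side of \eqref{eq:A} is asymptotic to $\frac{16}{3\pi}n^2$.

The quantity $\E\|G\|_{X^*}$ is the ground state energy of a spin glass, and for Hilbert spaces it is known. For $k\ge3$ put
\[
E_k:=\frac{k+z}{\sqrt{k(1+z)}},\qquad\text{where $z>0$ solves}\quad\frac{1+z}{z^2}\log(1+z)-\frac1z=\frac1k .
\]
For instance, $E_3\approx1.657$ and $E_4\approx1.794$. If $G$ is standard Gaussian in $(\mathbb R^n)^{\otimes k}$, then
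\begin{align}
\E\max_{|x|=1}\langle G,x^{\otimes k}\rangle&\sim E_k\sqrt n,\label{eq:spin}\\
\E\max_{|x_1|=\dots=|x_k|=1}\langle G,x_1\otimes\dots\otimes x_k\rangle&\sim E_k\sqrt{kn}.\label{eq:inj}
\end{align}
For \eqref{eq:spin} see \cite{ABC,CS,Sub}. In \eqref{eq:inj}, the upper bound is due to Dartois and McKenna \cite{DM} and the lower bound to Bates and Sohn \cite{BS}.

\begin{cor}\label{cor:hilbert}
Let $k\ge3$. If $p_1=\dots=p_k=2$, then
\[
\vrad(B_X)\sim\frac{\sqrt k\,E_k}{n^{(k-1)/2}},\qquad
\E\|G\|_X\sim\frac{n^{k-1/2}}{\sqrt k\,E_k},\qquad
\vr(X)\le\sqrt k\,E_k+o(1).
\]
If $p_1=\dots=p_k=\infty$, then $\vr(X)\sim n^{-k/2}\,\E\max_{x_i\in\{-1,1\}^n}\langle G,x_1\otimes\dots\otimes x_k\rangle$.
\end{cor}

We turn to quantum states on $(\mathbb C^n)^{\otimes k}$, where now $k\ge2$. The set of separable states is
\[
\mathrm{Sep}:=\conv\{x_1x_1^*\otimes\dots\otimes x_kx_k^*:\ x_i\in\mathbb C^n,\ |x_i|=1\},
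\]
and all other states are called entangled. Let $\mathrm{BP}$ be the set of Hermitian operators $W$ of trace one such that $\operatorname{tr}(W\rho)\ge0$ for all $\rho\in\mathrm{Sep}$. Volumes are taken in the hyperplane of trace one, with the Hilbert--Schmidt metric. The order of $\vrad(\mathrm{Sep})$ was found by Aubrun and Szarek \cite{AS}, and that of $\vrad(\mathrm{BP})$, for $k=2$, by Szarek, Werner and \.Zyczkowski \cite{SWZ}.

\begin{thmalpha}\label{thm:B}
For every $k\ge2$,
\[
\vrad(\mathrm{Sep})\sim\frac{\sqrt{2k}\,E_{2k}}{n^{k-1/2}}
\qquad\text{and}\qquad
\vrad(\mathrm{BP})\sim\frac1{E_{2k}\sqrt{2kn}}.
\]
\end{thmalpha}

A random induced state $\rho_s$ is obtained from a uniformly distributed pure state on $(\mathbb C^n)^{\otimes k}\otimes\mathbb C^s$ by tracing out $\mathbb C^s$. Aubrun, Szarek and Ye \cite{ASY} proved that $\rho_s$ passes from being typically entangled to being typically separable at a sharp threshold $s_0$, and that
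\[
c_kn^{2k-1}\le s_0\le C_kn^{2k-1}\log^2n.
\]
The logarithm comes from the $MM^*$-estimate for general convex bodies. General estimates of this kind lose a logarithmic factor even in their optimal form (compare \cite{PP}), and to our knowledge the order of $s_0$ has remained open. We determine both the order and the constant.

\begin{thmalpha}\label{thm:C}
Let $k\ge2$ and let $s=s(n)$ satisfy $s/n^{2k-1}\to\lambda\in(0,\infty)$. Then
\[
\lim_{n\to\infty}\mathbb P(\rho_s\text{ is separable})=
\begin{cases}
0&:\ \lambda<1/(2kE_{2k}^2),\\
1&:\ \lambda>1/(2kE_{2k}^2).
\end{cases}
\]
In particular, the bipartite threshold is $s_0\sim n^3/(4E_4^2)\approx0.0777\,n^3$.
\end{thmalpha}

In all three theorems the task is to write a Gaussian tensor as an efficient combination of elementary tensors. We average the elementary tensors under a low-temperature Gibbs measure and show that, after a little smoothing, only the linear term of the Hermite expansion survives. Hermite expansions were used to study chaos in spin glasses by Chatterjee \cite{Cha}, and in combination with symmetries by Eldan \cite{Eld}. Our bound for the coefficients in terms of overlap moments is modelled on the low-degree analysis of spiked tensors; see \cite{KWB}. The new step is to apply such a bound to the Gibbs average and so obtain an asymptotically optimal decomposition. To evaluate the constant for separable states, we adapt the comparison method of \cite{BS} to complex overlaps.

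Section~\ref{sec:background} collects the standard tools. Section~\ref{sec:gibbs} contains the main estimate, and Section~\ref{sec:proj} the proof of Theorem~\ref{thm:A}. Separable states are treated in Sections~\ref{sec:width} and~\ref{sec:threshold}.

\section{Some background on convex bodies and Gaussian analysis}\label{sec:background}

The unit ball of a projective tensor product is the convex hull of the elementary tensors formed from the unit balls of the factors. We write $|\cdot|$ for the Euclidean norm of a vector or tensor. For a bounded set $K\subset\mathbb R^N$, put $w(K):=\E\sup_{x\in K}\langle G,x\rangle$.

If $K$ is a convex body with $0$ in its interior, then $\|z\|_K:=\inf\{t>0:z\in tK\}$ denotes its gauge, which need not be even. The polar body satisfies $w(K^\circ)=\E\|G\|_K$. Polar integration with Jensen's inequality on the left, and Urysohn's inequality on the right, give
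\[
\frac{\E|G|}{w(K^\circ)}\le\vrad(K)\le\frac{w(K)}{\E|G|}.
\]
The same holds with $K$ and $K^\circ$ interchanged. Since $\E|G|\sim\sqrt N$ as $N\to\infty$, the one-sided estimate
\begin{equation}\label{eq:goal}
w(K)\,w(K^\circ)\le(1+o(1))N
\end{equation}
implies
\begin{equation}\label{eq:round}
w(K)\,w(K^\circ)\sim N,\qquad \vrad(K)\sim\frac1{\vrad(K^\circ)}\sim\frac{w(K)}{\sqrt N}.
\end{equation}

Let $m$ be a smooth map from $\mathbb R^N$ to a Euclidean space, bounded together with each of its derivatives. It has an orthogonal expansion $m=\sum_{j\ge0}m_j$ in Gaussian $L_2$, where $m_j$ is the Hermite component of degree $j$ and
\begin{equation}\label{eq:hermite}
\E|m_j(G)|^2=\frac1{j!}\,\bigl|\E\nabla^jm(G)\bigr|^2 .
\end{equation}
For $0<t<1$, Mehler's formula reads
\begin{equation}\label{eq:mehler}
\E\,m\bigl(tz+\sqrt{1-t^2}\,G\bigr)=\sum_{j\ge0}t^jm_j(z).
\end{equation}
By hypercontractivity, each coordinate $f$ of $m_j$ satisfies $\|f\|_{L_3}\le2^{j/2}\|f\|_{L_2}$. These facts can be found in \cite{Jan}.

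\section{Linearising Gibbs Averages via Group Invariance}\label{sec:gibbs}

Let $\Gamma$ be a compact group of orthogonal maps of a Euclidean space $\cM$, with Haar probability measure $du$. Let $\cH\subset\cM$ be an invariant subspace on which every self-adjoint operator of $\cM$ commuting with $\Gamma$ acts as a scalar. In this section $G$ is standard Gaussian in $\cH$. For a compact invariant subset $\Sigma$ of the Euclidean unit ball of $\cM$, define the overlap moments
\[
\delta_\ell:=\sup_{\sigma\in\Sigma}\Bigl(\int_\Gamma|\langle\sigma,u\sigma\rangle|^\ell\,du\Bigr)^{1/\ell}.
\]
Fix a finite set $\Sigma_0\subset\Sigma$, and let $\mu$ be the law of $u\sigma$, where $u\in\Gamma$ and $\sigma\in\Sigma_0$ are independent and uniformly distributed. For $\beta>0$, consider the Gibbs average
\[
m(z):=\frac{\int\sigma\,e^{\beta\langle z,\sigma\rangle}\,d\mu(\sigma)}{\int e^{\beta\langle z,\sigma\rangle}\,d\mu(\sigma)}\in\conv\Sigma,\qquad z\in\cH .
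\]

\begin{proposition}\label{prop:gibbs}
The point $m_0\in\conv\Sigma$ is fixed by $\Gamma$. We have $m_1(z)=cz$, where
\begin{equation}\label{eq:c}
c\,\dim\cH\ge\E\max_{\sigma\in\Sigma_0}\langle G,\sigma\rangle-\frac{\log\#\Sigma_0}{\beta}.
\end{equation}
Moreover, for every $j\ge1$,
\begin{equation}\label{eq:mj}
\bigl(\E|m_j(G)|^2\bigr)^{1/2}\le\bigl|\E\nabla^jm(G)\bigr|\le\beta^j\,(j+1)^{j+1}\,\delta_{j+1}^{(j+1)/2}.
\end{equation}
\end{proposition}

\begin{proof}
Put $F(z):=\beta^{-1}\log\int e^{\beta\langle z,\sigma\rangle}\,d\mu(\sigma)$ for $z\in\cM$, so that $m$ is the restriction of $\nabla F$ to $\cH$. Both $F$ and the law of $G$ are $\Gamma$-invariant. Hence the symmetric tensor
\[
\Psi_\ell:=\E\nabla^\ell F(G)\in\cM^{\otimes\ell}
\]
is fixed by $u^{\otimes\ell}$ for all $u\in\Gamma$. For $\ell=1$ this is the first assertion. For $\ell=2$ it shows that $\Psi_2$ acts on $\cH$ as a scalar $c$, that is, $m_1(z)=cz$.

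Since $F$ is convex and $F(0)=0$,
\[
c\,\dim\cH=\E\langle G,m(G)\rangle\ge\E F(G).
\]
By concavity of the logarithm,
\[
F(z)\ge\int_\Gamma\max_{\sigma\in\Sigma_0}\langle z,u\sigma\rangle\,du-\frac{\log\#\Sigma_0}\beta ,
\]
and \eqref{eq:c} follows.

The tensor $\beta^{1-\ell}\nabla^\ell F(z)$ is the $\ell$th cumulant of the Gibbs measure. By the moment--cumulant formula, it is a sum over the partitions $\mathcal P$ of $\{1,\dots,\ell\}$, with coefficients $(-1)^{\#\mathcal P-1}(\#\mathcal P-1)!$, of averages of tensors $\sigma_1\otimes\dots\otimes\sigma_\ell$ with $\sigma_a\in\Sigma$. The moduli of the coefficients add up to at most the number of ordered partitions, hence to at most $\ell^\ell$. Averaging over $\Gamma$ does not change $\Psi_\ell$, so
\[
|\Psi_\ell|\le\beta^{\ell-1}\ell^\ell\sup_{\sigma_1,\dots,\sigma_\ell\in\Sigma}\Bigl|\int_\Gamma u\sigma_1\otimes\dots\otimes u\sigma_\ell\,du\Bigr|.
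\]
Invariance of the Haar measure and H\"older's inequality give
\[
\Bigl|\int_\Gamma u\sigma_1\otimes\dots\otimes u\sigma_\ell\,du\Bigr|^2
=\int_\Gamma\prod_{a=1}^\ell\langle\sigma_a,u\sigma_a\rangle\,du\le\delta_\ell^\ell .
\]
Finally, $\E\nabla^jm(G)$ is the orthogonal projection of $\Psi_{j+1}$ onto $\cM\otimes\cH^{\otimes j}$. Together with \eqref{eq:hermite}, this proves \eqref{eq:mj}.
\end{proof}

In both applications we shall have $\log\#\Sigma_0=O(n\log n)$, and we take
\[
\beta:=\sqrt n\,\log^2n,\qquad t:=1-\frac1{\log n},\qquad D:=\lfloor\log^3n\rfloor .
\]
The last term in \eqref{eq:c} is then $o(\sqrt n)$. We write $\Lambda$ for a power of $\log n$ whose exponent depends only on $k$ and may change from line to line.

\begin{cor}\label{cor:gauge}
Let $K$ be a convex body in a subspace of $\cM$ containing $\cH$. Assume that $\Sigma-m_0\subset K$ and that $\|z\|_K\le n^{O(1)}|z|$ on this subspace. Then
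\begin{equation}\label{eq:gauge}
tc\,\E\|G\|_K\le1+\sum_{j=2}^D\E\|-m_j(G)\|_K+o(1).
\end{equation}
\end{cor}

\begin{proof}
The left-hand side of \eqref{eq:mehler} lies in $\conv\Sigma$. Therefore
\[
tc\,G+\sum_{j\ge2}t^jm_j(G)\in K
\]
almost surely. Since $|m|\le1$, the part of the sum with $j>D$ has $L_2$-norm at most $t^{D+1}\le e^{-\log^2n}$. Subadditivity of the gauge now gives \eqref{eq:gauge}.
\end{proof}

\section{An Upper Bound for the Projective Norm via Gibbs Averages}\label{sec:proj}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By \eqref{eq:round}, it suffices to prove \eqref{eq:goal}, with $N=n^k$, for some multiple $K$ of $B_X$. Suppose first that all $p_i\ge2$. Put
\[
U_i:=n^{1/p_i-1/2}B_{p_i}^n,\qquad K:=\conv\{x_1\otimes\dots\otimes x_k:x_i\in U_i\}.
\]
Then $n^{-1/2}B_\infty^n\subset U_i\subset B_2^n$. Optimising the signs in one factor shows that $w(K)\ge\sqrt{2n/\pi}$, and \eqref{eq:inj} shows that $w(K)=O(\sqrt n)$.

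\emph{Step 1: the group and the invariant set.}
If $p_i=2$, let $\Gamma_i:=O(n)$ and $V_i:=U_i$. If $p_i>2$, let $\Gamma_i$ be the group of signed permutations and
\[
V_i:=\{x\in U_i:\|x\|_\infty\le n^{-1/2}\log n\}.
\]
Let $\Gamma:=\Gamma_1\otimes\dots\otimes\Gamma_k$ act on $\cM=\cH=(\mathbb R^n)^{\otimes k}$, and let $\Sigma:=\{x_1\otimes\dots\otimes x_k:x_i\in V_i\}$. An operator commuting with the sign changes in all factors is diagonal, and if it also commutes with the permutations, it is scalar. So Proposition~\ref{prop:gibbs} applies, and $m_0=0$.

For $x\in V_i$ and $\ell\ge2$, the $L_\ell(\Gamma_i)$-norm of $\langle x,ux\rangle$ is at most $\sqrt{\ell/n}\,\log n$. For $O(n)$ this is the usual bound for a coordinate on the sphere. For signed permutations it follows from Khintchine's inequality applied to the signs. Consequently,
\begin{equation}\label{eq:delta}
\delta_\ell\le\Lambda\,n^{-k/2},\qquad 2\le\ell\le D+1.
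\end{equation}

\emph{Step 2: the linear term.}
Let $2<p_i<\infty$ and $x\in U_i$. The coordinates of $x$ of modulus greater than $n^{-1/2}\log n$ have sum of squares at most $(\log n)^{2-p_i}$. Hence, for every $i$, each point of $U_i$ is within Euclidean distance $o(1)$ of $V_i$. Replacing one factor at a time and using \eqref{eq:inj}, we get $w(\Sigma)\ge w(K)-o(\sqrt n)$.

Let $\Sigma_0$ consist of the products of points from $n^{-k}$-nets of the $V_i$, chosen so that $\log\#\Sigma_0=O(n\log n)$. Then $w(\Sigma_0)\ge w(\Sigma)-o(1)$, and \eqref{eq:c} yields
\begin{equation}\label{eq:cA}
c\ge(1-o(1))\,\frac{w(K)}N .
\end{equation}

\emph{Step 3: the higher terms.}
The Bohnenblust--Hille inequality \cite{BH} bounds the $\ell_{2k/(k+1)}$-norm of the coefficients of a $k$-linear form on $\ell_\infty^n$ by $C_k$ times its norm. By duality and the inclusions $n^{-1/2}B_\infty^n\subset U_i$,
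\[
\|z\|_K\le C_k\,n^{k/2}\|z\|_r,\qquad r:=\frac{2k}{k-1}\in(2,3].
\]
In particular, Corollary~\ref{cor:gauge} applies. The map $m_j$ is $\Gamma$-equivariant, so all coordinates of $m_j(G)$ have the same $L_2$-norm. Since $N^{1/r-1/2}=n^{-1/2}$, hypercontractivity gives
\[
\E\|m_j(G)\|_K\le C_k\,2^{j/2}\,n^{(k-1)/2}\bigl(\E|m_j(G)|^2\bigr)^{1/2}.
\]
Inserting \eqref{eq:mj} and \eqref{eq:delta}, we obtain for $2\le j\le D$
\[
\E\|m_j(G)\|_K\le\Lambda^{j+1}\,n^{\frac{k-1}2+\frac j2-\frac{k(j+1)}4}
=\Lambda^2\bigl(\Lambda\,n^{-(k-2)/4}\bigr)^{j-1}.
\]
As $k\ge3$, the sum of these terms is $o(1)$. Thus \eqref{eq:gauge} gives $c\,w(K^\circ)\le1+o(1)$, and \eqref{eq:goal} follows from \eqref{eq:cA}.

\emph{Step 4: exponents below $2$.}
We adjoin such factors one at a time. Suppose that a symmetric body $K\subset\mathbb R^N$ satisfies \eqref{eq:goal}, has $w(K)\ge\sqrt{2n/\pi}$, and is the convex hull of elementary tensors of Euclidean norm at most one. Let $p<2$ and
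\[
K':=\conv\{x\otimes y:x\in B_p^n,\ y\in K\}\subset\mathbb R^{nN}.
\]
Decomposing $G$ into its $n$ slices gives $w(K'^\circ)\le n\,w(K^\circ)$.

Keeping the $\lceil\sqrt n\,\rceil$ largest coordinates and discretising, we find a set $Q\subset B_2^n$ of cardinality $e^{o(n)}$ such that each point of $B_p^n$ is within distance $o(1)$ of $Q$. By \eqref{eq:inj} and Gaussian concentration,
\[
w(K)\le w(K')\le\E\max_{x\in Q}\,\sup_{y\in K}\langle G,x\otimes y\rangle+o(\sqrt n)
\le w(K)+\sqrt{2\log\#Q}+o(\sqrt n).
\]
Hence $w(K')\sim w(K)$, and $K'$ inherits the three properties assumed of $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hilbert}]
Combine Theorem~\ref{thm:A} with \eqref{eq:vr} and \eqref{eq:inj}. If all $p_i=2$, decomposing a tensor into its $n^{k-1}$ fibres shows that the embedding norm is at most $n^{(k-1)/2}$. If all $p_i=\infty$, the embedding norm equals one, by duality and Parseval's identity on the discrete cube.
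\end{proof}

\section{The Mean Width of the Separable States via Positivity of Overlaps}\label{sec:width}

From now on $k\ge2$, and $\cS:=\mathrm{Sep}-n^{-k}I$ is regarded as a convex body in the space of traceless Hermitian operators on $(\mathbb C^n)^{\otimes k}$. To compute $w(\cS)$ we need a Sudakov--Fernique inequality in which the covariances are compared only at non-negative overlaps. It is a variant of Talagrand's positivity principle. The proof follows the standard route through the Ghirlanda--Guerra identities \cite[Chapter~3]{Pan}, and we include it because our overlaps are complex. Let $\mathbb D$ be the closed unit disc.

\begin{lemma}\label{lem:comparison}
Let $\varphi:\mathbb D^r\to\mathbb R$ be continuous, with $\varphi\le0$ on $[0,1]^r$. For each $n$, let $S_n$ be a finite set with $\log\#S_n=O(n)$, and let $q:S_n\times S_n\to\mathbb D^r$ be a map each of whose coordinates is the Gram matrix of unit vectors in a complex Hilbert space. Let $Y$ and $Z$ be centred Gaussian processes on $S_n$ with unit variances such that
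\[
\E Y_xY_{x'}-\E Z_xZ_{x'}\le\varphi(q(x,x')),\qquad x,x'\in S_n .
\]
Then $\E\max Y\ge\E\max Z-o(\sqrt n)$.
\end{lemma}

\begin{proof}
Enumerate the functions $z\mapsto\operatorname{Re}(z^a\bar z^{a'})$, $a,a'\in\mathbb N_0^r$, as $R_1,R_2,\dots$ Their span is dense in the real continuous functions on $\mathbb D^r$ that are invariant under $z\mapsto\bar z$. By the Schur product theorem, $R_l\circ q$ is the covariance of a centred Gaussian process $h_l$ with unit variances. Take $Y,Z,h_1,h_2,\dots$ independent.

Fix $b>0$. For $\tau\in[0,1]$ and $t_l\in[T_l,2T_l]$, where $T_l:=2^{-l}n^{1/3}$, put
\[
H:=b\sqrt n\bigl(\sqrt\tau\,Y+\sqrt{1-\tau}\,Z\bigr)+\sum_lt_lh_l,\qquad
\Phi:=\log\sum_{x\in S_n}e^{H_x},\qquad\phi:=\E\Phi .
\]
Let $[\,\cdot\,]$ denote the average over independent samples $x^1,x^2,\dots$ from the measure proportional to $e^H$, and put $q_{ij}:=q(x^i,x^j)$. We write $\E_t$ for the average over independent uniformly distributed $t_l$. We claim that
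\begin{equation}\label{eq:claim}
\limsup_{n\to\infty}\ \sup_\tau\ \E_t\E[\varphi(q_{12})]\le0 .
\end{equation}

This implies the lemma. Indeed, Gaussian integration by parts gives $\partial_\tau\phi\ge-\frac12b^2n\,\E[\varphi(q_{12})]$. By Jensen's inequality, the terms $t_lh_l$ change $\phi$ by at most $\frac12\sum_lt_l^2=o(n)$. Integrating in $\tau$, we obtain
\[
b\sqrt n\,\E\max Y+\log\#S_n\ge b\sqrt n\,\E\max Z-o(n),
\]
and $b$ may be taken arbitrarily large.

To prove \eqref{eq:claim}, fix $l$ and denote derivatives in $t_l$ by primes. We have
\[
\phi'=\E[h_l]=t_l\bigl(1-\E[R_l(q_{12})]\bigr)\in[0,2t_l],\qquad\phi''=\E\bigl[(h_l-[h_l])^2\bigr],
\]
so $\E_t\phi''\le4$. By convexity, for $0<y\le T_l$,
\[
|\Phi'(t_l)-\phi'(t_l)|\le\phi'(t_l+y)-\phi'(t_l-y)+\frac1y\sum_{v\in\{t_l-y,\,t_l,\,t_l+y\}}|\Phi(v)-\phi(v)|.
\]
The Gaussian Poincar\'e inequality gives $\operatorname{Var}\Phi=O(n)$. The right-hand side therefore has $\E_t\E$-average at most $12y+O(\sqrt n/y)$. Taking $y=n^{1/4}$ and using $\Phi'=[h_l]$, we see that
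\[
\Delta_l:=t_l^{-1}\,\E\bigl[\,|h_l-\E[h_l]|\,\bigr]
\]
satisfies $\E_t\Delta_l\to0$, uniformly in $\tau$.

Suppose that \eqref{eq:claim} fails. Since $\varphi$ is bounded, we can choose $\tau$ and $(t_l)$ along a subsequence such that $\E[\varphi(q_{12})]\ge\eta>0$ and $\Delta_l\to0$ for every $l$. Along a further subsequence the array $(q_{ij})$ converges in law under $\E[\,\cdot\,]$. Let $f$ be a continuous function of $(q_{ii'})_{i,i'\le j}$. Integration by parts gives
\[
\E[f\,h_l(x^1)]=t_l\,\E\Bigl[f\Bigl(\sum_{i=1}^jR_l(q_{1i})-jR_l(q_{1,j+1})\Bigr)\Bigr],
\]
and the left-hand side differs from $\E[f]\,\E[h_l]$ by at most $t_l\Delta_l\|f\|_\infty$. Hence the limit array satisfies
\begin{equation}\label{eq:GG}
j\,\E fR(q_{1,j+1})=\E f\;\E R(q_{12})+\sum_{i=2}^j\E fR(q_{1i})
\end{equation}
for $R=R_l$. By density and a monotone class argument, \eqref{eq:GG} holds for all bounded Borel $f$ and all bounded Borel $R$ invariant under conjugation.

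Let $A\subset\mathbb D^r\setminus[0,1]^r$ be compact and invariant under conjugation, and let $\alpha:=\mathbb P(q_{12}\in A)$ for the limit array. Let $\Omega_j$ be the event that $q_{ii'}\in A$ for all $i<i'\le j$. With $f=\mathbf 1_{\Omega_j}$ and $R=1-\mathbf 1_A$, identity \eqref{eq:GG} becomes
\[
j\,\mathbb P(\Omega_j,\ q_{1,j+1}\notin A)=(1-\alpha)\,\mathbb P(\Omega_j).
\]
Exchangeability and a union bound give $\mathbb P(\Omega_{j+1})\ge\alpha\,\mathbb P(\Omega_j)$.

If $\alpha>0$, then no $\Omega_j$ is empty. Ramsey's theorem and compactness then provide $z\in A$ such that, for each coordinate $\zeta$ of $z$, there are unit vectors $v_1,v_2,\dots$ with $\langle v_i,v_{i'}\rangle=\zeta$ whenever $i<i'$. Apply the Cauchy--Schwarz inequality to the means of the first $j$ and the next $j$ vectors. This gives
\[
|\zeta|\le\frac1j+\Bigl(1-\frac1j\Bigr)\operatorname{Re}\zeta\qquad\text{for all }j.
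\]
Thus $z\in[0,1]^r$, which is impossible. It follows that $\alpha=0$ for every such $A$, so $q_{12}\in[0,1]^r$ almost surely. This contradicts $\E\varphi(q_{12})\ge\eta$.
\end{proof}

\begin{proposition}\label{prop:width}
We have $w(\cS)\sim E_{2k}\sqrt{2kn}$.
\end{proposition}

\begin{proof}
Let $G$ be standard Gaussian in the space of all Hermitian operators, and put
\[
W_x:=\langle G,x_1x_1^*\otimes\dots\otimes x_kx_k^*\rangle .
\]
The component of $G$ along $I$ adds the same centred variable to every $W_x$. Hence $w(\cS)=\E\max W$. Moreover, $\E W_xW_{x'}=\prod_i|q_i|^2$, where $q_i:=\langle x_i,x_i'\rangle$.

All processes in this proof are indexed by products of spheres of dimension $O(n)$, and their canonical metrics are bounded by a constant times the Euclidean one. By Dudley's entropy bound, restricting to an $\eta$-net changes the expected maxima by $O(\eta\sqrt{n\log(1/\eta)})$. For fixed $\eta$ there are such nets with $e^{O(n)}$ points, so Lemma~\ref{lem:comparison} applies to the full index sets.

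For the lower bound, identify $\mathbb C^n$ with $\mathbb R^{2n}$ and let
\[
Z_x:=k^{-1/2}\sum_{i=1}^k\langle G_i,x_i^{\otimes2k}\rangle,
\]
with independent standard Gaussian $G_i\in(\mathbb R^{2n})^{\otimes2k}$. The difference of the covariances of $W$ and $Z$ is
\[
\prod_i|q_i|^2-\frac1k\sum_i(\operatorname{Re}q_i)^{2k}.
\]
This is non-positive on $[0,1]^k$ by the arithmetic--geometric mean inequality. By Lemma~\ref{lem:comparison} and \eqref{eq:spin},
\[
\E\max W\ge\sqrt k\,E_{2k}\sqrt{2n}-o(\sqrt n).
\]

For the upper bound, note that $W_x$ does not depend on the phases of the $x_i$. By the intermediate value theorem, we may restrict to $x_i=(a_i+\mathrm i\,b_i)/\sqrt2$ with unit vectors $a_i,b_i\in\mathbb R^n$. Let
\[
Y_x:=\langle G',a_1\otimes b_1\otimes\dots\otimes a_k\otimes b_k\rangle,
\]
with $G'$ standard Gaussian in $(\mathbb R^n)^{\otimes2k}$. Writing $r_i:=\langle a_i,a_i'\rangle$ and $r_i':=\langle b_i,b_i'\rangle$, we have $\operatorname{Re}q_i=(r_i+r_i')/2$. Therefore
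\[
\E Y_xY_{x'}-\E W_xW_{x'}\le\prod_ir_ir_i'-\prod_i\Bigl(\frac{r_i+r_i'}2\Bigr)^2 ,
\]
and the right-hand side is non-positive on $[0,1]^{2k}$. Lemma~\ref{lem:comparison} and \eqref{eq:inj} give $\E\max W\le E_{2k}\sqrt{2kn}+o(\sqrt n)$.
\end{proof}

\section{The Entanglement Threshold via Gibbs Averages}\label{sec:threshold}

Gurvits and Barnum \cite{GB} showed that $I+z$ lies in the separable cone whenever $z$ is Hermitian and $|z|\le2^{1-k/2}$. For traceless $z$ this gives
\begin{equation}\label{eq:GB}
\|z\|_{\cS}\le2^{k/2-1}\,n^k\,|z| .
\end{equation}

\begin{proposition}\label{prop:sep}
We have $w(\cS)\,w(\cS^\circ)\le(1+o(1))\,n^{2k}$.
\end{proposition}

\begin{proof}
Let $\cM$ be the space of Hermitian operators on $(\mathbb C^n)^{\otimes k}$, on which $\Gamma=U(n)^k$ acts by conjugation. For $J\subset\{1,\dots,k\}$, let $\cM_J$ be the span of the elementary tensors whose factors are traceless for $i\in J$ and equal to $I$ for $i\notin J$. These spaces form an orthogonal decomposition of $\cM$ into irreducible, pairwise inequivalent representations. We may thus apply Section~\ref{sec:gibbs} with
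\[
\cH:=\cM_{\{1,\dots,k\}},\qquad\dim\cH=(n^2-1)^k,
\]
and with $\Sigma$ the set of pure product states. The only invariant state is $n^{-k}I$, so $m_0=n^{-k}I$, and Corollary~\ref{cor:gauge} applies to $K=\cS$.

\emph{Step 1: the linear term.}
Write a standard Gaussian traceless operator as $G+G^\perp$, with $G\in\cH$ and $G^\perp\in\cH^\perp$. Since $\dim\cH^\perp\le kn^{2k-2}$, estimate \eqref{eq:GB} gives
\begin{equation}\label{eq:perp}
w(\cS^\circ)\le\E\|G\|_{\cS}+O(n^{2k-1}).
\end{equation}
Let $\Sigma_0$ be an $n^{-2k}$-net of $\Sigma$ with $\log\#\Sigma_0=O(n\log n)$. For $\sigma\in\Sigma$, the variance of $\langle G^\perp,\sigma\rangle$ is at most $1-(1-1/n)^k\le k/n$. Its expected maximum over $\Sigma_0$ is therefore $O(\sqrt{\log n})$. By \eqref{eq:c} and Proposition~\ref{prop:width},
\begin{equation}\label{eq:cB}
c\ge(1-o(1))\,n^{-2k}\,w(\cS),
\end{equation}
and the right-hand side has order $n^{1/2-2k}$. In view of \eqref{eq:perp} and \eqref{eq:cB}, it remains to prove that $c\,\E\|G\|_{\cS}\le1+o(1)$.

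\emph{Step 2: the higher terms.}
For a unit vector $x\in\mathbb C^n$ and $\ell\in\mathbb N$,
\[
\int_{U(n)}|\langle x,ux\rangle|^{2\ell}\,du=\binom{n+\ell-1}\ell^{-1}\le(\ell/n)^\ell .
\]
Hence $\delta_\ell\le(\ell/n)^k$. By \eqref{eq:mj} and \eqref{eq:GB}, for $2\le j\le D$,
\[
\E\|-m_j(G)\|_{\cS}\le\Lambda^{j+1}\,n^{k+\frac j2-\frac{k(j+1)}2}
=\Lambda^3\,n^{1-k/2}\bigl(\Lambda\,n^{-(k-1)/2}\bigr)^{j-2}.
\]
If $k\ge3$, the sum over $2\le j\le D$ is $o(1)$, and \eqref{eq:gauge} finishes the proof. If $k=2$, the sum over $3\le j\le D$ is $o(1)$, and only $m_2$ is left.

\emph{Step 3: the quadratic term for $k=2$.}
By \eqref{eq:mj}, we have $|\E\nabla^2m(G)|\le\Lambda n^{-2}$. Let $P$ be the orthogonal projection onto $\cH$. Since $m$ has constant trace, $m_2-Pm_2$ takes values in $\cM_{\{1\}}\oplus\cM_{\{2\}}$.

If $z=y\otimes I$ or $z=I\otimes y$ with $y$ traceless, then $n^{-2}I+z$ is separable whenever it is positive semidefinite. Thus $\|z\|_{\cS}\le n^2\|y\|_{\mathrm{op}}\le n^{3/2}|z|$, and
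\begin{equation}\label{eq:local}
\E\|Pm_2(G)-m_2(G)\|_{\cS}\le\Lambda\,n^{-1/2}.
\end{equation}

Now let $\Psi\in\cH^{\otimes3}$ be the projection of $\Psi_3$. This tensor is symmetric and invariant, and $|\Psi|\le\Lambda n^{-2}$. Contracting it with $z\in\cH$ gives a self-adjoint operator $\Psi(z)$ on $\cH$. If $G'$ is an independent copy of $G$, then
\[
-Pm_2(G)=\tfrac12\,\E_{G'}\bigl(\Psi(G')G'-\Psi(G)G\bigr)
=\E_{G'}\,\Psi\Bigl(\frac{G'+G}{\sqrt2}\Bigr)\frac{G'-G}{\sqrt2}.
\]
The vectors $(G'\pm G)/\sqrt2$ are independent and standard Gaussian. A linear contraction of a standard Gaussian vector is dominated by it in the convex order. Together with Jensen's inequality, this gives
\[
\E\|-Pm_2(G)\|_{\cS}\le\E\|\Psi(G)G'\|_{\cS}\le\E\|\Psi(G)\|_{\mathrm{op}}\;\E\|G\|_{\cS}.
\]

Let $(e_a)$ be an orthonormal basis of $\cH$. The operator $\sum_a\Psi(e_a)^2$ commutes with $\Gamma$ and has trace $|\Psi|^2$, so it equals $|\Psi|^2/\dim\cH$ times the identity. The non-commutative Khintchine inequality (see \cite[Section~4]{Tro}) yields
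\[
\E\|\Psi(G)\|_{\mathrm{op}}\le C\sqrt{\log\dim\cH}\;\Bigl\|\sum_a\Psi(e_a)^2\Bigr\|_{\mathrm{op}}^{1/2}\le\Lambda\,n^{-4}=o(c),
\]
where the last step uses \eqref{eq:cB}. Combining this with \eqref{eq:gauge}, \eqref{eq:local} and Step~2, we arrive at
\[
tc\,\E\|G\|_{\cS}\le1+o(1)+o(c)\,\E\|G\|_{\cS}.
\]
The last term can be absorbed into the left-hand side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Proposition~\ref{prop:sep} is \eqref{eq:goal} for $K=\cS$ and $N=n^{2k}-1$. Directly from the definitions, $\mathrm{BP}=n^{-k}(I-\cS^\circ)$. Both assertions now follow from \eqref{eq:round} and Proposition~\ref{prop:width}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We use the reduction of Aubrun, Szarek and Ye. Put $d:=n^k$. By \cite[Proposition~3.1]{ASY}, as $d\to\infty$ and $s/d\to\infty$,
\[
\E\|\rho_s-d^{-1}I\|_K\sim\frac{w(K^\circ)}{d\sqrt s},
\]
uniformly over convex bodies $K$ of traceless Hermitian matrices having $0$ as an interior point. For $K=\cS$, Propositions~\ref{prop:width} and~\ref{prop:sep} and \eqref{eq:round} give
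\begin{equation}\label{eq:limit}
\E\|\rho_s-d^{-1}I\|_{\cS}\longrightarrow\frac1{E_{2k}\sqrt{2k\lambda}}.
\end{equation}

Write $\rho_s=MM^*$, with $M$ uniformly distributed on the Hilbert--Schmidt unit sphere of $\mathbb C^{d\times s}$. The set $\{\|M\|_{\mathrm{op}}\le3/\sqrt d\}$ has probability at least $1-e^{-c_0s}$ for an absolute constant $c_0>0$. By \eqref{eq:GB}, the function $M\mapsto\|MM^*-d^{-1}I\|_{\cS}$ is $O(\sqrt d)$-Lipschitz on this set and is $O(d)$ everywhere. Apply L\'evy's concentration inequality to a Lipschitz extension, on a sphere of dimension $2ds-1$. It follows that $\|\rho_s-d^{-1}I\|_{\cS}$ converges in probability to the limit in \eqref{eq:limit}. The state $\rho_s$ is separable exactly when this gauge is at most one, and the theorem follows.
\end{proof}

Our method does not give the exact asymptotics of the embedding norm in \eqref{eq:vr} for Hilbert spaces, because it controls typical tensors only. By Theorem~\ref{thm:A}, the volume ratio is asymptotically the quotient of the average and the least injective norm of a tensor of Euclidean norm one. We expect, but cannot prove, that no tensor does asymptotically better than a random one.

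\begin{conjecture}
If $k\ge3$ and $p_1=\dots=p_k=2$, then $\vr(X)\to1$. Equivalently,
\[
\bigl\|\id:\ell_2^{n^k}\to X\bigr\|\sim\frac{n^{(k-1)/2}}{\sqrt k\,E_k}.
\]
\end{conjecture}

\end{document}
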